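\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kf}{\Bbbk}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tate}{\widehat{\coh}{}}
\newcommand{\sa}{\underline{a}}

\title[Nilpotent elements in Green rings]
{Nilpotent elements in Green rings of finite groups
and abelian extensions of Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

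\begin{document}

\begin{abstract}
We prove that the Green ring of a finite group in characteristic $p$ is
semisimple if and only if the Sylow $p$-subgroups are cyclic or Klein four
groups. The new case is that of elementary abelian $2$-groups of rank at least
three. For every prime $p$ and every group of $p$-rank at least three, we obtain
nilpotent elements of all orders. They come from a general construction that
turns representations of a free group into modules for $(\Z/p)^3$, and that
preserves and reflects all homogeneous relations among tensor products.
We deduce the corresponding criterion for the Green rings of twisted Drinfel'd
doubles and of cocentral abelian extensions of Hopf algebras.
\end{abstract}

\maketitle

\section{Introduction}

In 1962, Green began the study of the ring $a(\kf G)$ formed by the modules for
a finite group $G$ over a field $\kf$ of characteristic $p$, under direct sum and
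tensor product \cite{green62}. He raised the problem of whether it is
{\em semisimple}, that is, whether ring homomorphisms $a(\kf G)\rightarrow\C$
distinguish modules in the way that characters distinguish ordinary
representations. He showed that this is so for cyclic $p$-groups. O'Reilly
extended the result to groups with cyclic Sylow $p$-subgroups \cite{oreilly65},
and Conlon to groups whose Sylow $2$-subgroups are Klein four groups
\cite{conlon66}. Zemanek then found nonzero nilpotent elements, which no such
homomorphism can detect \cite{zemanek71,zemanek73}, and Benson and Carlson gave a
cohomological method for producing them \cite{benson-carlson86}. (See also
\cite{heldner94}, and \cite{benson24} for a recent account of Green rings.)
These examples cover the Sylow subgroups that are neither cyclic nor elementary
abelian $2$-groups. To our knowledge, the last case has been open ever since:
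{\em Is the Green ring of $(\Z/2)^r$ semisimple when $r\geq 3$?}
The cohomological method uses periodic modules of even period, whereas periodic
modules for an elementary abelian $2$-group have period one.

The same question governs a larger family of rings. Witherspoon reduced the
semisimplicity of the Green ring of the Drinfel'd double of $G$ to that of Green
rings of subgroups of $G$ \cite{witherspoon96}. She later gave a formula for the
tensor product of modules for any cocentral abelian extension of Hopf algebras,
as an instance of a general product on rings graded by conjugacy classes
\cite{witherspoon04}. The components of that formula are Green groups of twisted
group algebras, so the structure of these rings again depends on Green's problem.

In this paper we answer the question in the negative, and thereby complete the
solution of Green's problem in Theorem \ref{classification}:
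{\em The Green ring of $G$ is semisimple if and only if the Sylow $p$-subgroups
of $G$ are cyclic or Klein four groups.}
The failure in rank three is severe. We show in Theorem \ref{orders} that
{\em if $G$ contains $(\Z/p)^3$, for any prime $p$, then $a(\kf G)$ has
nilpotent elements of every order.} Both results hold over every field of
characteristic $p$.

In Section 2 we give the construction behind these theorems. The proper
nontrivial subgroups of $E=(\Z/p)^3$ form a graph whose fundamental group $F$ is
free of rank $p^3$. A representation of $F$ is a local system on this graph, and
we use it to twist suitable complexes of permutation modules for $E$.
Theorem \ref{twisting} gives a product formula for the twisted complexes, and
shows that the local system can be recovered from their Tate cohomology.
It follows that the tensor product of $\kf E$-modules reproduces faithfully all
homogeneous relations in the Green ring of every group with at most $p^3$
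generators. Larger elementary abelian groups do the same for all finitely
generated groups (Corollary \ref{universal}).

Coefficient systems on posets of $p$-subgroups were used to build modules by Ronan
and Smith \cite{ronan-smith85}. Twisting of rank one underlies the work of Balmer
\cite{balmer13} and Grodal \cite{grodal23} on endotrivial modules, and our
construction is modeled on theirs. For a $p$-group, the poset of all nontrivial
subgroups is contractible and carries no interesting local systems. We remove the
large subgroups, at the price of working with modules of proper support, and we
allow local systems of any rank.

In Section 3 we apply the construction. Square-zero elements for a few small
groups yield nilpotent elements of large order for wreath products. We transport
these to $(\Z/p)^3$ and then induce them to $G$. The square-zero elements are a
form of the Benson--Carlson examples. We include a short proof of what we need
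about them, so that the classification relies on earlier work only for the cases
in which the ring is semisimple. We do not determine which orders occur when the
$p$-rank is one or two.

In Section 4 we turn to an abelian extension $H=(\kf G)^*\#_\sigma^\tau L$.
Using the product formula of \cite{witherspoon04}, we prove that the Green ring
of $H$, which need not be commutative, has no nonzero nil ideals exactly when the
Sylow $p$-subgroups of $L$ are cyclic or Klein four groups
(Theorem \ref{hopf}). In particular, this determines the twisted Drinfel'd
doubles whose Green rings have nilpotent elements.

\section{Twisting by local systems}

Let $\kf$ be a field of characteristic $p>0$. All modules are finite dimensional,
and $\otimes=\otimes_\kf$. For any group $\Gamma$, the {\em Green ring}
$a(\kf\Gamma)$ is the free abelian group on the isomorphism classes of
indecomposable $\kf\Gamma$-modules, with product induced by $\otimes$.
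By the Krull--Schmidt Theorem, modules with the same class are isomorphic.
The {\em order} of a nilpotent element $x$ is the least $n$ for which $x^n=0$.

For finite $\Gamma$, let $\sa(\kf\Gamma)$ be the quotient of $a(\kf\Gamma)$ by the
ideal spanned by the projective modules. The stable module category is the
quotient of the derived category $D^b(\kf\Gamma)$ by the bounded complexes of
projective modules \cite{rickard89}, compatibly with tensor products and
restriction. Thus a bounded complex $M$ has a class $[M]\in\sa(\kf\Gamma)$.
It also has Tate cohomology groups $\tate^i(\Gamma,M)$, which agree with its
hypercohomology for large $i$. A surjection of bounded complexes whose kernel
consists of free modules is a stable isomorphism.

Fix an elementary abelian $p$-group $E$ of rank $r\geq 3$. Let $\cP$ be the set of
its subgroups of order $p$ or $p^2$. In this section $C$ always denotes a subgroup
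of order $p$, and $B$ one of order $p^2$. We regard $\cP$ as a graph, with an edge
for each inclusion $C<B$. It is connected, since two distinct subgroups of order
$p$ generate one of order $p^2$. If $N_i$ is the number of subgroups of order
$p^i$, then $\cP$ has $(p+1)N_2$ edges, so its fundamental group $F$ is free of
rank
$$pN_2-N_1+1.$$
This number is $p^3$ when $r=3$, and tends to infinity with $r$.

A {\em coefficient system} $\rho$ consists of finite dimensional vector spaces
$\rho(A)$ for $A\in\cP$, and linear maps $\rho_{B,C}:\rho(B)\rightarrow\rho(C)$
for $C<B$. Put $\rho_{A,A}=\id$. Then
\begin{equation}\label{transitive}
\rho_{A',A''}\circ\rho_{A,A'}=\rho_{A,A''}\ \mbox{ whenever }A\geq A'\geq A''
\mbox{ in }\cP .
\end{equation}
Coefficient systems are representations of a quiver, so they satisfy the
Krull--Schmidt Theorem. Let $a(\cP)$ be the free abelian group on the isomorphism
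classes of indecomposable ones. We call $\rho$ a {\em local system} if every
$\rho_{B,C}$ is bijective. The choice of a spanning tree identifies local systems,
under the vertexwise tensor product, with $\kf F$-modules. We therefore identify
$a(\kf F)$ with the subgroup of $a(\cP)$ spanned by local systems. Note that
$\Aut(E)$ acts on $\cP$, and hence on $a(\kf F)$ by ring automorphisms.

Let $Y$ be a bounded cochain complex of $\kf E$-modules. We consider the following
properties.
\begin{itemize}
\item[(Y1)] (cells) Each term of $Y$ has a given basis that is permuted by $E$.
Call the basis elements {\em cells}, write $E_\alpha$ for the stabilizer of a cell
$\alpha$, and write $d\alpha=\sum_\beta[\alpha:\beta]\beta$. Then
$E_\beta\leq E_\alpha$ whenever $[\alpha:\beta]\neq0$.
\item[(Y2)] (small stabilizers) $|E_\alpha|\leq p^2$ for every cell $\alpha$.
\item[(Y3)] (splitting) For each $B$, the restriction of $Y$ to $B$ is isomorphic
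in $D^b(\kf B)$ to $\kf\oplus\kf[-n_1]\oplus\cdots\oplus\kf[-n_m]$, with all
$n_j>0$.
\end{itemize}
Each property is preserved by tensor products, the cell $\alpha\otimes\alpha'$
having stabilizer $E_\alpha\cap E_{\alpha'}$. Each is also preserved on twisting
the action by an automorphism of $E$. A complex with all three properties is given
in Example \ref{spheres}.

Suppose that $Y$ satisfies (Y1) and (Y2), and let $\rho$ be a local system. Define
$$Y(\rho):=\bigoplus_{E_\alpha\neq1}\rho(E_\alpha)\otimes\alpha ,$$
graded by the degrees of the cells. Since $E$ is abelian, we have
$E_{g\alpha}=E_\alpha$, and we let $g\in E$ act by
$g(v\otimes\alpha)=v\otimes g\alpha$. Set
$$d(v\otimes\alpha):=\sum_{E_\beta\neq1}[\alpha:\beta]\,
\rho_{E_\alpha,E_\beta}(v)\otimes\beta .$$
This map commutes with $E$. If $E_\gamma\neq1$, then every $\beta$ with
$[\beta:\gamma]\neq0$ has $E_\beta\neq1$. So by (\ref{transitive}), the component
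of $d^2(v\otimes\alpha)$ at $\gamma$ is
$\sum_\beta[\alpha:\beta][\beta:\gamma]\rho_{E_\alpha,E_\gamma}(v)=0$.
Thus $Y(\rho)$ is a complex of $\kf E$-modules. It is additive in $\rho$, so
$\rho\mapsto[Y(\rho)]$ extends to an additive map
$$a(\kf F)\rightarrow\sa(\kf E),\qquad y\mapsto Y(y).$$

In the other direction, to a module or bounded complex $M$ we attach a coefficient
system $W(M)$ by
$$W(M)(B):=\tate^0(B,M)\Big/\bigcap_{C<B}\Ker(\res^B_C),\qquad
W(M)(C):=\sum_{B>C}\Ima(\res^B_C).$$
Here $\res^B_C:\tate^0(B,M)\rightarrow\tate^0(C,M)$ is restriction, and it induces
the structure maps of $W(M)$. As $W$ is an additive functor on the stable
category, it defines an additive map $w:\sa(\kf E)\rightarrow a(\cP)$.

\begin{thm}\label{twisting}
Let $Y$ and $Y'$ satisfy (Y1) and (Y2), and let $y,y'\in a(\kf F)$.
\begin{itemize}
\item[{\rm (i)}] $Y(y)\cdot Y'(y')=(Y\otimes Y')(yy')$ in $\sa(\kf E)$.
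\item[{\rm (ii)}] For each $A\in\cP$, we have
$\Res^E_AY(y)=(\dim y)\Res^E_A[Y]$.
\item[{\rm (iii)}] If $Y$ also satisfies (Y3), then $w(Y(y))=y$.
\end{itemize}
\end{thm}

By part (ii), a single subgroup in $\cP$ sees only the dimension of a local
system. Part (iii) says that the restriction maps between these subgroups,
taken together, retain all of its monodromy.

\begin{proof}[Proof of Theorem \ref{twisting}]
By additivity, we may take $y$ and $y'$ to be local systems $\rho$ and $\rho'$.

(i) The complex $Y(\rho)\otimes Y'(\rho')$ is the sum of the spaces
$$\rho(E_\alpha)\otimes\rho'(E_{\alpha'})\otimes(\alpha\otimes\alpha')
\qquad(E_\alpha\neq1,\ E_{\alpha'}\neq1).$$
Put $A=E_\alpha\cap E_{\alpha'}$. By (Y1), the summands with $A=1$ form a
subcomplex. Since $E$ permutes these summands freely, the subcomplex consists of
free modules. The other summands are indexed by exactly those cells of
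$Y\otimes Y'$ that have nontrivial stabilizer. On each of them apply the
isomorphism
$$\rho_{E_\alpha,A}\otimes\rho'_{E_{\alpha'},A}:
\rho(E_\alpha)\otimes\rho'(E_{\alpha'})\longrightarrow(\rho\otimes\rho')(A).$$
These maps commute with $E$, and with the differentials by (\ref{transitive}).
They identify the quotient complex with $(Y\otimes Y')(\rho\otimes\rho')$, which
proves (i).

(ii) Fix $A\in\cP$. The cells with $E_\alpha\cap A=1$ span a subcomplex of $Y$
consisting of free $\kf A$-modules. Let $Y_A$ be the quotient. For a cell with
$E_\alpha\cap A\neq1$, define the isomorphism
$$\theta_{\alpha,A}:=(\rho_{A,E_\alpha\cap A})^{-1}\circ
\rho_{E_\alpha,E_\alpha\cap A}:\rho(E_\alpha)\longrightarrow\rho(A).$$
If $E_\beta\leq E_\alpha$ and $E_\beta\cap A\neq1$, then
$\theta_{\beta,A}\circ\rho_{E_\alpha,E_\beta}=\theta_{\alpha,A}$. Indeed, by
(\ref{transitive}), both sides become $\rho_{E_\alpha,E_\beta\cap A}$ on composing
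with $\rho_{A,E_\beta\cap A}$. So the maps $\theta_{\alpha,A}$, extended by zero
on the remaining summands, define a surjection of complexes
$Y(\rho)\rightarrow\rho(A)\otimes Y_A$. Its kernel consists of free
$\kf A$-modules. We obtain stable isomorphisms over $A$,
\begin{equation}\label{zigzag}
Y(\rho)\longrightarrow\rho(A)\otimes Y_A\longleftarrow\rho(A)\otimes Y,
\end{equation}
where $A$ acts trivially on $\rho(A)$. This proves (ii).

(iii) If $C<B$ and $C\leq E_\alpha$, then
$\theta_{\alpha,C}=\rho_{B,C}\circ\theta_{\alpha,B}$, again by (\ref{transitive}).
Hence the diagrams (\ref{zigzag}) for $B$ and for $C$ are compatible with
$\rho_{B,C}$ and the projection $Y_B\rightarrow Y_C$. It follows that
$$\tate^0(A,Y(\rho))\cong\rho(A)\otimes\tate^0(A,Y)\qquad(A\in\cP),$$
in such a way that restriction from $B$ to $C$ becomes
$\rho_{B,C}\otimes\res^B_C$. The maps $\rho_{B,C}$ are bijective, so
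$W(Y(\rho))\cong\rho\otimes W(Y)$. It remains to show that $W(Y)$ is the constant
system $\kf$.

By (Y3), the lowest cohomology of $Y$ is $\coh^0(Y)\cong\kf$, and this gives a
morphism $\iota:\kf\rightarrow Y$ in $D^b(\kf E)$. Let $1_A\in\tate^0(A,Y)$ be the
image under $\iota$ of $1\in\tate^0(A,\kf)=\kf$. Then $\res^B_C1_B=1_C$.
There are no nonzero morphisms $\kf\rightarrow\kf[-n]$ in $D^b(\kf B)$ for $n>0$,
so over $B$ the morphism $\iota$ is an isomorphism onto the first summand in (Y3).
Therefore $1_B$ and $1_C$ are nonzero, and
$$\tate^0(B,Y)=\kf1_B\oplus\bigoplus_j\tate^{-n_j}(B,\kf).$$
For $n>0$, the restriction $\tate^{-n}(B,\kf)\rightarrow\tate^{-n}(C,\kf)$ is the
transfer $\coh_{n-1}(B,\kf)\rightarrow\coh_{n-1}(C,\kf)$. This is zero: Its
composite with $\coh_{n-1}(C,\kf)\rightarrow\coh_{n-1}(B,\kf)$ is multiplication
by $p$, and the latter map is injective because $C$ is a direct factor of $B$.
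So for every $C<B$, the map $\res^B_C$ has kernel
$\bigoplus_j\tate^{-n_j}(B,\kf)$ and image $\kf1_C$. Thus $W(Y)(A)$ has basis
$1_A$ for each $A\in\cP$, as required.
\end{proof}

\begin{ex}\label{spheres} (Products of spheres.)
A nontrivial character $\chi:E\rightarrow\C^\times$ makes $E$ act on the unit
circle by rotations. Triangulate this circle as a regular $3p$-gon. For each
subgroup $T\leq E$ of order $p^3$, let $X_T$ be the join of the circles belonging
to the characters that are nontrivial on $T$. This is a triangulated sphere of
positive dimension. An element of $E$ that stabilizes a simplex fixes it
pointwise, so we may orient the simplices invariantly, and then the simplicial
cochain complex $C^*(X_T;\kf)$ satisfies (Y1). Hence so does
$$Y:=\bigotimes_TC^*(X_T;\kf).$$
Since $T$ stabilizes no simplex of $X_T$, no cell of $Y$ is fixed by a subgroup of
order $p^3$. This gives (Y2).

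Given $B$ and $T$, some character is trivial on $B$ and nontrivial on $T$, so $B$
fixes a vertex of $X_T$. Over $B$, the complex $C^*(X_T;\kf)$ is therefore the
direct sum of $\kf$ and the cochains relative to that vertex. The second summand
has one-dimensional cohomology, in degree $\dim X_T$, and the $p$-group $B$ acts
trivially on it. So this summand is isomorphic to $\kf[-\dim X_T]$, and (Y3)
follows.
\end{ex}

\begin{cor}\label{universal}
Let $\Gamma$ be a finitely generated group. For all sufficiently large $r$ there
is an additive map $\Phi:a(\kf\Gamma)\rightarrow\sa(\kf(\Z/p)^r)$, taking classes
of modules to classes of modules, such that
$$f(y_1,\ldots,y_m)=0\quad\Longleftrightarrow\quad
f(\Phi(y_1),\ldots,\Phi(y_m))=0$$
for all $y_1,\ldots,y_m\in a(\kf\Gamma)$ and all homogeneous integer polynomials
$f$ of positive degree. If $\Gamma$ is generated by $p^3$ elements, we may take
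$r=3$.
\end{cor}

\begin{proof}
Choose $r$ so that $\Gamma$ is a quotient of $F$. Inflation embeds $a(\kf\Gamma)$
as a subring of $a(\kf F)$. Let $\Phi(y):=Y(y)$, with $Y$ as in Example
\ref{spheres}. If $f$ has degree $n$, then Theorem \ref{twisting}(i) gives
$$f(\Phi(y_1),\ldots,\Phi(y_m))=Y^{\otimes n}\bigl(f(y_1,\ldots,y_m)\bigr).$$
The complex $Y^{\otimes n}$ satisfies (Y1)--(Y3), so the map
$y\mapsto Y^{\otimes n}(y)$ is injective by Theorem \ref{twisting}(iii).
\end{proof}

\section{Nilpotent elements in Green rings of finite groups}

In this section we construct nilpotent elements of all orders (Theorem
\ref{orders}) and determine the groups with semisimple Green ring (Theorem
\ref{classification}). The field $\kf$ is still an arbitrary field of
characteristic $p$. Extension of scalars is injective on Green rings, by the
Noether--Deuring Theorem.

If $Q$ is a $p$-group, then its projective modules are free. So for each
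$x\in\sa(\kf Q)$, the element $|Q|x$ has a unique preimage
$\widetilde x\in a(\kf Q)$ of dimension zero. We have $\widetilde x^{\,n}=0$ if and
only if $x^n=0$, since a multiple of $[\kf Q]$ of dimension zero is zero.

We first record the standard fact that induction preserves nilpotence.

\begin{lem}\label{induction}
Let $A$ be a subgroup of a finite group $G$. If $x\in a(\kf A)$ is nilpotent, then
so is $\Ind_A^Gx$.
\end{lem}

\begin{proof}
We use induction on $|A|$. By the Mackey formula, $z:=\Res^G_A\Ind_A^Gx$ is a sum
of conjugates of $x$ and of elements induced from nilpotent elements for proper
subgroups of $A$. All of these are nilpotent, and hence so is $z$. By Frobenius
reciprocity, $(\Ind_A^Gx)^{n+1}=\Ind_A^G(xz^n)$.
\end{proof}

The next lemma is a version of the construction of Benson and Carlson
\cite{benson-carlson86}. We add an invariant that will show that the elements
survive induction.

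\begin{lem}\label{seed}
Let $Q=\Z/p\times\Z/p$ if $p$ is odd, and let $Q$ be one of $\Z/4\times\Z/2$,
$D_8$, $Q_8$ if $p=2$. There are an element $x\in\sa(\kf Q)$ and an
$\Aut(Q)$-invariant additive map $f:\sa(\kf Q)\rightarrow\Z$ such that $x^2=0$
and $f(x)=2$.
\end{lem}

\begin{proof}
Choose a cyclic subgroup $C$ of index $p$ in $Q$, and note that $|C|\geq3$.
Let $X$ be the unit circle, on which $Q$ acts by rotations through a faithful
character of $Q/C$, and let $K$ be its cochain complex for an invariant
triangulation. Write $\kappa=[K]$ and $s=[\kf[-1]]$. The homeomorphism
$(u,v)\mapsto(u,u^{-1}v)$ identifies $X\times X$ equivariantly with the product of
$X$ and a circle with trivial action. Hence $K\otimes K\cong K\oplus K[-1]$ in
$D^b(\kf Q)$, and
\begin{equation}\label{square}
\kappa^2=\kappa(1+s).
\end{equation}

There is a two-dimensional complex representation of $Q$ on whose unit sphere
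$S^3$ the group $C$ acts freely. If $Q$ is abelian, take two copies of a character
that is faithful on $C$, and otherwise take the irreducible one. Then $Q$ acts
freely on $X\times S^3$, so $K\otimes C^*(S^3;\kf)$ is stably zero. Tensoring $K$
with the triangle
$\kf\rightarrow C^*(S^3;\kf)\rightarrow\kf[-3]\rightarrow\kf[1]$ gives a stable
isomorphism $K[-3]\cong K[1]$. Thus $s^4\kappa=\kappa$. Let
$$x:=\kappa(1-s+s^2-s^3).$$
By (\ref{square}) we have $x\kappa=\kappa(1-s^4)=0$, and therefore $x^2=0$.

For a bounded complex $M$, let $f_i(M)$ be the dimension of the subspace
$\coh^1(Q,\kf)\cdot\tate^i(Q,M)$ of $\tate^{i+1}(Q,M)$. Then $f:=f_0$ is additive
and $\Aut(Q)$-invariant, and
$$f(x)=f_0(K)-f_{-1}(K)+f_{-2}(K)-f_{-3}(K).$$
As $f_i(K)$ depends only on $i$ modulo $4$, we may compute it for large $i$.
In that range $\tate^i(Q,K)=\coh^i(\pi,\kf)$, where $\pi=Q\times_{Q/C}\Z$ is the
fundamental group of the aspherical space $X\times_QEQ$. It is an extension
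$$1\rightarrow C\rightarrow\pi\rightarrow\Z\rightarrow1 .$$
The space $\coh^1(Q,\kf)$ has a basis $\xi,\eta$, where $\eta$ is inflated from
$Q/C$ and $\xi$ has nonzero restriction to $C$. The pullback of $\eta$ to $\pi$ is
inflated from a generator of $\coh^1(\Z,\kf)$. Each $\coh^i(C,\kf)$ is
one-dimensional, so the $p$-group $Q/C$ acts trivially on it. The spectral
sequence of the extension therefore gives exact sequences
$$0\rightarrow\eta\cdot\coh^i(\pi,\kf)\rightarrow\coh^{i+1}(\pi,\kf)
\stackrel{\res}{\longrightarrow}\coh^{i+1}(C,\kf)\rightarrow0,$$
in which the first term is one-dimensional. Consequently
$$f_i(K)=1+\dim\bigl(\res(\xi)\cdot\coh^i(C,\kf)\bigr).$$
Since $|C|\geq3$, the ring $\coh^*(C,\kf)$ is the tensor product of an exterior
algebra on $\res(\xi)$ and a polynomial algebra on a class of degree two.
So $f_i(K)$ is $2$ for even $i$ and $1$ for odd $i$, and $f(x)=2$.
\end{proof}

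From now on $E$ has rank three, so that $F$ is free of rank $p^3$.

\begin{lem}\label{free}
The nilpotent elements of $a(\kf F)$ that are fixed by $\Aut(E)$ have unbounded
orders.
\end{lem}

\begin{proof}
By Lemma \ref{seed}, there are a $p$-group $Q$ on two generators and a nonzero
element $z\in a(\kf Q)$ with $z^2=0$. Let $z_i\in a(\kf Q^n)$ be the inflation of
$z$ along the $i$th projection. Then $z_1\cdots z_n\neq0$. To see this we may
assume that $\kf$ is algebraically closed. An outer tensor product of
indecomposable modules is then indecomposable and determines its factors, so that
$a(\kf Q)^{\otimes n}$ embeds in $a(\kf Q^n)$.

Let $\Gamma=Q\wr\Z/n$ and $y=\Ind_{Q^n}^\Gamma z_1$. By Lemma \ref{induction}, $y$
is nilpotent. Its restriction to $Q^n$ is $z_1+\cdots+z_n$, whose $n$th power is
$n!\,z_1\cdots z_n$. Thus $y^n\neq0$. The group $\Gamma$ is generated by three
elements, so $a(\kf\Gamma)$ embeds in $a(\kf F)$. Hence the nilpotent elements of
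$a(\kf F)$ have unbounded orders.

Let $m=|\Aut(E)|$, and suppose that all invariant nilpotent elements have order at
most $N$. Any nilpotent $y$ is a root of the polynomial
$\prod_{g\in\Aut(E)}(t-{}^gy)$, whose $m$ lower coefficients are invariant and
nilpotent. The ideal $I$ that they generate satisfies $I^{mN}=0$ and contains
$y^m$. So $y^{m^2N}=0$ for every nilpotent $y$, a contradiction.
\end{proof}

We can now treat all groups of $p$-rank at least three.

\begin{thm}\label{orders}
Let $G$ be a finite group containing a subgroup $E\cong(\Z/p)^3$. For every
$n\geq2$ there is an element $z\in a(\kf G)$ with $z^n=0$ and $z^{n-1}\neq0$.
\end{thm}

\begin{proof}
By Lemma \ref{free}, choose a nilpotent $y\in a(\kf F)$ that is fixed by $\Aut(E)$
and has order at least $n^2$. Let $Y$ be as in Example \ref{spheres}, and put
$x=Y(y)$. By Theorem \ref{twisting}(i), $x$ is nilpotent. By Lemma
\ref{induction}, so is
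$$u:=\Ind_E^G\widetilde x\in a(\kf G).$$

We compute the image $\underline u$ of $\Res^G_Eu$ in $\sa(\kf E)$ by the Mackey
formula. Since $y$ is nilpotent, $\dim y=0$. So by Theorem \ref{twisting}(ii), $x$
restricts to zero on every proper subgroup of $E$, and only the double cosets
contained in $N_G(E)$ contribute. For $g\in N_G(E)$ we have
${}^gx=({}^gY)({}^gy)=({}^gY)(y)$. Hence
$$\underline u=|E|\sum_{g\in N_G(E)/E}({}^gY)(y).$$
Every tensor product of the complexes ${}^gY$ satisfies (Y1)--(Y3). Parts (i) and
(iii) of Theorem \ref{twisting} now give
$$w(\underline u^{\,j})=|N_G(E)|^j\,y^j\qquad(j\geq1).$$
Thus the order $N$ of $u$ is at least that of $y$, so $N\geq n^2$.
For $j=\lceil N/n\rceil$ we have $(n-1)j<N\leq nj$, and $z=u^j$ has order $n$.
\end{proof}

\begin{thm}\label{classification}
Let $G$ be a finite group and $\kf$ a field of characteristic $p$. The following
are equivalent:
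\begin{itemize}
\item[{\rm (i)}] The Sylow $p$-subgroups of $G$ are cyclic, or $p=2$ and they are
Klein four groups.
\item[{\rm (ii)}] The ring $a(\kf G)$ is semisimple, that is, the ring
homomorphisms $a(\kf G)\rightarrow\C$ separate its elements.
\item[{\rm (iii)}] The ring $a(\kf G)$ has no nonzero nilpotent elements.
\end{itemize}
\end{thm}

\begin{proof}
For algebraically closed $\kf$, the implication from (i) to (ii) is due to Green
and O'Reilly in the cyclic case \cite{green62,oreilly65}, and to Conlon in the
Klein four case \cite{conlon66}. It follows for all $\kf$ by extension of scalars.
Clearly (ii) implies (iii).

Suppose that (i) fails. A $p$-group that does not contain $\Z/p\times\Z/p$ is
cyclic or generalized quaternion. So if $p$ is odd, then $G$ contains
$\Z/p\times\Z/p$. If $p=2$, then $G$ contains either $Q_8$, or a Klein four group
lying in a subgroup of order $8$. Thus $G$ contains $(\Z/2)^3$ (with $p=2$) or one
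of the groups $Q$ of Lemma \ref{seed}. In the first case, (iii) fails by Theorem
\ref{orders}.

In the second case, let $x$ and $f$ be as in Lemma \ref{seed}. The element
$u=\Ind_Q^G\widetilde x$ is nilpotent by Lemma \ref{induction}. Every proper
subgroup of $Q$ satisfies (i), hence (iii), so $\widetilde x$ restricts to zero on
it. The Mackey formula gives
$\Res^G_Qu=\sum_{g\in N_G(Q)/Q}{}^g\widetilde x$, and $f$ takes the value
$2|N_G(Q)|$ on the image of this element in $\sa(\kf Q)$. So $u\neq0$.
\end{proof}

The nilpotent elements for $(\Z/2)^3$ can be given a concrete form.

\begin{ex} (Modules with the same tensor products.)
Let $p=2$ and $E=(\Z/2)^3$. There are nonisomorphic $\kf E$-modules $M$ and $N$
with
$$M\otimes M\cong M\otimes N\cong N\otimes N .$$
Take $Q=\Z/4\times\Z/2$ in the proof of Lemma \ref{seed}. As $Q$ is abelian, a
circle may be used in place of $S^3$, which gives $s^2\kappa=\kappa$. Then
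$\kappa\neq s\kappa$ because $x\neq0$, while
$\kappa^2=\kappa\cdot s\kappa=(s\kappa)^2$ by (\ref{square}).

Over a $p$-group, two complexes with the same Euler characteristic are stably
isomorphic to modules of the same dimension. Moreover, stably isomorphic modules
of the same dimension are isomorphic. So $K$ and $K[-1]$ yield nonisomorphic
$\kf Q$-modules $\rho$ and $\rho'$, of equal dimension, with
$\rho\otimes\rho\cong\rho\otimes\rho'\cong\rho'\otimes\rho'$. Regard them as local
systems by means of a surjection $F\rightarrow Q$. By Theorem \ref{twisting}, we
may take for $M$ and $N$ modules of equal dimension that represent $Y(\rho)$ and
$Y(\rho')$.
\end{ex}

Finally, we note a consequence for the Banach algebra $\widehat a(\kf G)$ studied
by Benson \cite{benson24}. This is the completion of $a(\kf G)\otimes_\Z\C$ in the
norm $\|\sum c_i[M_i]\|=\sum|c_i|\dim M_i$, where the $M_i$ are distinct
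indecomposable modules.

\begin{cor}
If $G$ contains $(\Z/p)^3$, then $\widehat a(\kf G)$ has elements of spectral
radius zero that are not nilpotent.
\end{cor}

\begin{proof}
Let $I$ be the closure of the nilradical. It lies in the Jacobson radical, so its
elements have spectral radius zero. If they were all nilpotent, then by Baire's
Theorem some closed set $\{z\in I\mid z^n=0\}$ would have nonempty interior in
$I$. The polynomial map $z\mapsto z^n$ would then vanish on $I$, contrary to
Theorem \ref{orders}.
\end{proof}

\section{Green rings of abelian extensions of Hopf algebras}

In this section we extend Theorem \ref{classification} to the (quasi) Hopf
algebras considered in \cite[Section 4]{witherspoon04}. We now assume that $\kf$
is {\em algebraically closed}.

Let a finite group $L$ act on a finite group $G$ by automorphisms, and write $L_g$
for the stabilizer of $g\in G$. Let $H=(\kf G)^*\#_\sigma^\tau L$ be a cocentral
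abelian extension, where $\sigma$ and $\tau$ satisfy the usual normalizations
$\sigma_1=1$ and $\tau_{1,g}=\tau_{g,1}=1$. Let $a(H)$ be its Green ring. We recall
what we need from \cite{kashina-mason-montgomery02} and \cite{witherspoon04}.

An $H$-module is a $G$-graded vector space $U=\bigoplus_gU_g$ with a twisted action
of $L$ that permutes the components. Each $U_g$ is a module for the twisted group
algebra $\kf_{\sigma_g}L_g$. Taking components at representatives
$g_1,\ldots,g_t$ of the $L$-orbits gives an additive isomorphism
$$a(H)\cong\bigoplus_{i=1}^ta(\kf_{\sigma_{g_i}}L_{g_i}).$$
For $y\in a(H)$, write $y_g\in a(\kf_{\sigma_g}L_g)$ for its component at $g$.
The tensor product has components
$(U\otimes U')_g=\bigoplus_{hl=g}U_h\otimes U'_l$, and on $U_h\otimes U'_l$ the
diagonal action is rescaled by $\tau_{h,l}$. This leads to the product formula
\cite[Section 4]{witherspoon04}
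\begin{equation}\label{product}
(yy')_g=\sum_{(h,l)}\Ind_{L_h\cap L_l}^{L_g}
\bigl(\Res^{L_h}_{L_h\cap L_l}y_h\otimes\Res^{L_l}_{L_h\cap L_l}y'_l\bigr),
\end{equation}
where $(h,l)$ runs over representatives of the $L_g$-orbits of pairs with $hl=g$.
The modules concentrated in degree $1$ are the $\kf L$-modules. By the
normalization of $\tau$, they span a central subring $a(\kf L)$ of $a(H)$.

We will use Brauer quotients, following the method of Th\'evenaz
\cite{thevenaz88} that was applied to Drinfel'd doubles in \cite{witherspoon96}.
Let $A$ be a subgroup of $L$, and let $G^A$ be its fixed subgroup in $G$.
For $g\in G^A$, let $S_g(A)$ be the quotient of
$a(\kf_{\sigma_g}A)\otimes_\Z\Q$ by the span of the modules induced from proper
subgroups of $A$. By Frobenius reciprocity, the tensor product makes
$$S(A):=\bigoplus_{g\in G^A}S_g(A)$$
into a $G^A$-graded ring, with central subring $R(A):=S_1(A)$. Define
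$$\varphi_A:a(H)\rightarrow S(A),\qquad
\varphi_A(y):=\sum_{g\in G^A}\Res^{L_g}_Ay_g .$$
This is a ring homomorphism. Indeed, for $g\in G^A$ the group $A$ permutes the
summands $U_h\otimes U'_l$ of $(U\otimes U')_g$, and each orbit of length greater
than one contributes a module induced from a proper subgroup.

\begin{lem}\label{brauer}
Suppose that the Sylow $p$-subgroups of $L$ are cyclic or Klein four groups.
\begin{itemize}
\item[{\rm (i)}] Each $R(A)$ has no nonzero nilpotent elements.
\item[{\rm (ii)}] If $y\in a(H)$ is nonzero, then $\varphi_A(y)\neq0$ for some $A$.
\item[{\rm (iii)}] If $S(A)\neq0$, then each $S_g(A)$ is a free $R(A)$-module of
rank one, generated by a unit $u_g$ of $S(A)$.
\item[{\rm (iv)}] If $b\in S(A)$ is nilpotent, then its component $b_1\in R(A)$ is
zero.
\end{itemize}
\end{lem}

\begin{proof}
The rational Burnside ring of $A$ has an idempotent $e$ that restricts to zero on
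all proper subgroups, and such that $1-e$ is a linear combination of orbits $A/A'$
with $A'<A$ \cite[Chapter 5]{benson91}. Regard $e$ as an element of
$a(\kf A)\otimes_\Z\Q$. By Frobenius reciprocity, the span of the induced modules
in $a(\kf_{\sigma_g}A)\otimes_\Z\Q$ is the image of multiplication by $1-e$.
So $S_g(A)$ is isomorphic to the image of multiplication by $e$. In particular,
$R(A)$ is a direct factor of $a(\kf A)\otimes_\Z\Q$, and (i) follows from Theorem
\ref{classification}.

For (ii), choose $g$ with $y_g\neq0$, and a minimal subgroup $A\leq L_g$ for which
$z=\Res^{L_g}_Ay_g$ is nonzero. Then $(1-e)z=0$, so $ez=z\neq0$.

For (iii) we use Conlon's Induction Theorem \cite{conlon68}: The identity of
$a(\kf A)\otimes_\Z\Q$ is a linear combination of modules induced from subgroups
that have a normal $p$-subgroup with cyclic quotient. If $S(A)\neq0$, then
$R(A)\neq0$, so $A$ itself is such a group. Its Sylow $\ell$-subgroups are then
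cyclic for $\ell\neq p$. As $\kf^\times$ is divisible and has no $p$-torsion, it
follows that $\coh^2(A,\kf^\times)=0$. Hence $\kf_{\sigma_g}A$ has a
one-dimensional module, whose class we call $u_g$. The products $u_gu_{g^{-1}}$
and $u_{g^{-1}}u_g$ are classes of one-dimensional $\kf A$-modules, so $u_g$ is a
unit, and (iii) follows.

For (iv) we may assume that $S(A)\neq0$. Left multiplication by $b$ is a nilpotent
endomorphism of the free $R(A)$-module $S(A)$. Its trace is therefore nilpotent,
and so is zero by (i). In the basis $(u_g)$ every diagonal entry is $b_1$, so this
trace is $|G^A|b_1$.
\end{proof}

\begin{thm}\label{hopf}
The Green ring of $H=(\kf G)^*\#_\sigma^\tau L$ has no nonzero nil ideal if and
only if the Sylow $p$-subgroups of $L$ are cyclic or Klein four groups.
If $L$ contains $(\Z/p)^3$, then the center of $a(H)$ has nilpotent elements of
every order.
\end{thm}

\begin{proof}
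The subring $a(\kf L)$ is central, and a central nilpotent element generates a
nilpotent ideal. So the necessity of the condition, and the last assertion, follow
from Theorems \ref{classification} and \ref{orders}.

Conversely, assume the condition on $L$, and suppose that $y\neq0$ lies in a nil
ideal. By Lemma \ref{brauer}(ii), there are $A\leq L$ and $g\in G^A$ such that
$b=\varphi_A(y)$ has $b_g\neq0$. Let $V$ be any $\kf_{\sigma_{g^{-1}}}A$-module.
Let $y'\in a(H)$ be supported on the orbit of $g^{-1}$, with
$y'_{g^{-1}}=\Ind_A^{L_g}[V]$. By (\ref{product}) and Frobenius reciprocity,
$$(yy')_1=\Ind_A^L\bigl(\Res^{L_g}_Ay_g\otimes[V]\bigr)\in a(\kf L).$$
Since $yy'$ is nilpotent, Lemma \ref{brauer}(iv) shows that the restriction of this
element to $A$ has image zero in $R(A)$. By the Mackey formula, that image is the
sum of the $N_L(A)/A$-conjugates of $b_g[V]$. The classes $[V]$ span
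$S_{g^{-1}}(A)$, so
\begin{equation}\label{trace}
\sum_{n\in N_L(A)/A}{}^n(b_gv)=0\qquad\mbox{for all }v\in S_{g^{-1}}(A).
\end{equation}
Put $c=b_gu_g^{-1}$, a nonzero element of $R(A)$. Taking $v=u_g^{-1}c^{j-1}$ in
(\ref{trace}) gives $\sum_n({}^nc)^j=0$ for all $j\geq1$. As $R(A)$ is a
commutative $\Q$-algebra, Newton's identities show that the elementary symmetric
functions of the elements ${}^nc$ vanish. Hence $c^{|N_L(A):A|}=0$, contradicting
Lemma \ref{brauer}(i).
\end{proof}

When $L=G$ acts on itself by conjugation, and $\sigma$ and $\tau$ come from a
normalized three-cocycle $\omega$, the algebra $H$ is the twisted Drinfel'd double
$D^\omega(G)$. It is quasitriangular \cite{dpr90}, so its Green ring is
commutative, and Theorem \ref{hopf} takes the following form.

\begin{cor}
For any finite group $G$ and any three-cocycle $\omega$, the Green ring of
$D^\omega(G)$ has no nonzero nilpotent elements if and only if the Sylow
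$p$-subgroups of $G$ are cyclic or Klein four groups.
\end{cor}

\end{document}
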